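\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\noindent\textbf{\large On the minimum number of singular fibres over a general curve}

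\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\em Abstract.} Szpiro asked how few singular fibres a family of curves can have if it varies in moduli. Over the projective line, Beauville showed that the minimum is three. Over a very general curve of genus $g$, Landesman and Litt showed that at least one singular fibre is needed when the fibre genus is less than $\sqrt{g+1}$.

We determine the minimum over a very general curve of genus $g$. For every fibre genus $h$ with $3\le h\le \frac{4g}{15}+1$, it is exactly $\lceil 6g/5\rceil-1$. The lower bound combines the semipositivity of the bundle of quadratic differentials with a count of branch points over orbifolds. The extremal families come from double Hurwitz spaces. We also show that the pointed curves carrying a non-isotrivial family of genus $h$ have codimension at least $g-3h+3$ in moduli. The last section treats the bad reduction of abelian varieties.

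\medskip
\noindent{\em 2020 Mathematics Subject Classification.} 14D06, 14H10, 14H30

\medskip
\hrule
\tableofcontents

\section{Introduction}

Let $B$ be a smooth complex projective curve of genus $g$. A {\em fibration} over $B$ is a relatively minimal morphism from a smooth projective surface onto $B$ whose general fibre is a connected curve of genus $h\ge2$. It is {\em isotrivial} if its smooth fibres are all isomorphic. The search for non-isotrivial fibrations with few singular fibres began with a question of Szpiro. For $B=\PP^1$, Beauville proved that three singular fibres are necessary and that three suffice for every $h$~\cite{beauville}. He also proved that a semistable fibration needs at least four, and Tan raised this to five~\cite{tan}.

For $g\ge2$, singular fibres can be avoided altogether, as Kodaira discovered~\cite{kodaira}. In fact, every curve of genus at least two is the base of a smooth non-isotrivial fibration, provided that the fibre genus is allowed to be large~\cite{causin-polizzi}. Once $h$ is fixed, however, the complex structure of $B$ matters. The closest earlier result is the following.

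\begin{theorem}[Landesman and Litt~\cite{LL}]\label{thm:LL}
Let $(B;p_1,\dots,p_n)$ be an analytically very general hyperbolic pointed curve of genus $g$. If $B\setminus\{p_1,\dots,p_n\}$ carries a non-isotrivial smooth proper family of curves of genus $h$, then $h\ge\sqrt{g+1}$.
\end{theorem}

The singular fibres of a fibration need not lie over very general points, even when $B$ is very general. So Theorem~\ref{thm:LL} forces one singular fibre for small $h$, but says nothing more about their number.

\begin{definition}
Let $\sigma(g,h)$ be the least number of singular fibres of a non-isotrivial fibration of genus $h$ over a very general curve of genus $g$.
\end{definition}

\begin{problem}[Szpiro's question over a general base]\label{prob}
Determine $\sigma(g,h)$.
\end{problem}

We know of no earlier lower bound for $\sigma(g,h)$ that grows with $g$. Theorem~\ref{thm:main} solves Problem~\ref{prob} for every $h\ge3$ and all $g\ge\frac{15}{4}(h-1)$. The answer does not depend on $h$:
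\[
\sigma(g,h)=\Big\lceil\frac{6g}{5}\Big\rceil-1 .
\]
The proof has three parts, organised around the map from $B$ to the moduli space of the fibres.
\begin{itemize}
\item If this map is birational onto its image, a deformation argument produces at least $2g-3h+2$ singular fibres.
\item Otherwise, it factors through a hyperbolic orbifold structure on $\PP^1$. Comparison with the Euclidean orbifolds produces at least $\frac{6g}{5}-1$ singular fibres. The constant comes from the signature $(2,3,6)$.
\item A general curve has a rational function of degree about $\frac{6g}{5}$ with nearly all zeros triple and nearly all poles double. This function yields fibrations that attain the bound.
\end{itemize}

The first part follows Landesman and Litt in playing deformations of the base against a bound on the sections of a vector bundle. They work with variations of Hodge structure, where the relevant bundle has rank quadratic in $h$. We use quadratic differentials, where the rank is $3h-3$, together with a lemma of Arbarello and Cornalba~\cite{AC}. This argument also applies to bases that are far from general: the pointed curves that carry a non-isotrivial family have codimension at least $g-3h+3$ in $\cM_{g,n}$. In particular, the square root in Theorem~\ref{thm:LL} can be replaced by a linear function. This was asked in~\cite{LL}, and the question is recalled in~\cite{covering}, which studies families containing a very general fibre.

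Three cases remain open. For $h=2$, and for semistable fibrations, our lower bound holds but we do not determine the minimum. We also do not know the largest range of $h$ in which the formula is valid. Some restriction is necessary, by~\cite{causin-polizzi}.

The sections are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:background} collects what we need about very general curves, moduli spaces and Hurwitz spaces.
\item Section~\ref{sec:main} states and proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:consequences} gives the codimension bound and describes fibrations with few singular fibres.
\item Section~\ref{sec:abelian} extends the main result to abelian varieties.
\end{itemize}

\section{Background}\label{sec:background}

We work over $\C$, and the base curve always has genus $g\ge2$.

\subsection{Very general curves}

The {\em transcendence degree} of a curve, or of a pointed curve, is the dimension of the smallest $\Qbar$-subvariety of the moduli space that contains it. We call the curve {\em very general} if this subvariety is the whole moduli space. This excludes a countable union of proper subvarieties. Any two very general curves of genus $g$ are conjugate under $\mathrm{Aut}(\C)$, so $\sigma(g,h)$ is well defined. The next lemma is the classical count of parameters.

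\begin{lemma}\label{lem:general}
Let $\varphi:B\to Z$ be a map of degree $e\ge2$ from a very general curve to a smooth projective curve. Then $Z\cong\PP^1$, and $\varphi$ has at least $3g$ distinct branch points.
\end{lemma}

\begin{proof}
Let $Z$ have genus $q$, and let $b$ be the number of branch points. By the Riemann existence theorem, $B$ is defined over any algebraically closed field over which $Z$ and the branch points are defined. Hence $3g-3\le 3q-3+b$. If $q\ge1$, then the Riemann--Hurwitz formula gives $b\le 2g-2-4(q-1)$. This implies $3g-3\le 2g-2$, which is false. So $q=0$ and $b\ge3g$.
\end{proof}

\subsection{The moduli space of the fibres}\label{sec:moduli}

Write $\cM=\cM_h$ for the moduli stack of smooth curves of genus $h$, write $M$ for its coarse space, and put $m=\dim\cM=3h-3$. These spaces are defined over $\Qbar$. Our lower bounds use only two further facts.

\begin{itemize}
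\item[(H1)] Analytically, $\cM=[\X/\Gamma]$, where $\X$ is a bounded domain and $\Gamma$ acts properly discontinuously.
\item[(H2)] There is a smooth proper Deligne--Mumford stack $\oM\supset\cM$ with normal crossings boundary $\Delta$ such that the following holds. For every map from a smooth projective curve to $\oM$ whose image meets $\cM$, the pullback of $\Omega^1_{\oM}(\log\Delta)$ is nef.
\end{itemize}

Property (H1) is the Bers embedding of Teichm\"uller space~\cite{bers}. For (H2), take the Deligne--Mumford compactification. Its logarithmic cotangent bundle is $\pi_*\omega_\pi^{\otimes2}$, where $\pi$ is the universal curve~\cite{HM,ACG}. This bundle is nef on every complete one-parameter family of stable curves~\cite{kollar}.

A map $F:B\setminus S\to\cM$, with $S$ finite, is called {\em non-constant} if the induced map to $M$ is non-constant. It is called {\em primitive} if the induced map to $M$ is birational onto its image. A non-isotrivial fibration whose singular fibres lie over $S$ gives a non-constant map of this kind, and conversely.

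We will need two elementary bounds on sections.

\begin{lemma}\label{lem:sections}
Let $\cN$ be a globally generated coherent sheaf on $B$ of rank $r$ and of degree at most $2g-2+n$, where $n\ge0$.
\begin{enumerate}
\item[(i)] We have $h^0(\cN)\le 2g-2+n+r$.
\item[(ii)] If $\cN$ is locally free and $r\ge1$, then $h^0(\cN)\le g+n+r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choosing $r$ general sections gives an injection $\cO^r\to\cN$ whose cokernel has length $\deg\cN$. This proves (i).

In case (ii), any $r-1$ general sections are independent at every point, since their degeneracy locus has codimension two. So there is an exact sequence $0\to\cO^{r-1}\to\cN\to\det\cN\to0$. The line bundle $\det\cN$ embeds in one of degree $2g-1+n$, which has $g+n$ sections by Riemann--Roch.
\end{proof}

\subsection{Double Hurwitz spaces}\label{sec:hurwitz}

Let $\alpha$ and $\beta$ be partitions of $e\ge2$, of lengths $\ell(\alpha)$ and $\ell(\beta)$. The space $H_g(\alpha,\beta)$ parametrises connected genus $g$ covers $\varphi:B\to\PP^1$ with profile $\alpha$ over $0$, profile $\beta$ over $\infty$, and
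\[
b=2g-2+\ell(\alpha)+\ell(\beta)
\]
distinct simple branch points in $\C^*$. It is defined over $\Qbar$, and these branch points are local coordinates on it.

The space is non-empty. Start from a permutation of type $\alpha$ and join its cycles into an $e$-cycle using $\ell(\alpha)-1$ transpositions. Cut this into a permutation of type $\beta$ using $\ell(\beta)-1$ more, and then append $g$ pairs of equal transpositions. The result is a transitive monodromy representation of the required type.

Let $R\subset B$ be the divisor of the $b$ ramification points over $\C^*$. The tangent space of $H_g(\alpha,\beta)$ at $\varphi$ is $H^0(T_B(R)|_R)$. The Kodaira--Spencer map to $H^1(T_B)$ is the connecting homomorphism of
\begin{equation}\label{eq:schiffer}
0\longrightarrow T_B\longrightarrow T_B(R)\longrightarrow T_B(R)|_R\longrightarrow0 .
\end{equation}
In other words, moving a simple branch point is a Schiffer variation at the ramification point above it; see~\cite{AC,ACG}. The kernel is therefore $H^0(T_B(R))$. By Serre duality, the annihilator of the image is $H^0(K_B^{\otimes2}(-R))$.

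\section{The minimum number of singular fibres}\label{sec:main}

\begin{theorem}\label{thm:main}
For all $g\ge4$ and $h\ge2$, we have
\begin{equation}\label{eq:lower}
\sigma(g,h)\ge\min\Big\{\Big\lceil\frac{6g}{5}\Big\rceil-1,\ 2g-3h+2\Big\}.
\end{equation}
For all $g\ge4$ and $h\ge3$, we have $\sigma(g,h)\le\lceil 6g/5\rceil-1$. Consequently,
\[
\sigma(g,h)=\Big\lceil\frac{6g}{5}\Big\rceil-1
\qquad\text{whenever}\qquad 3\le h\le\frac{4g}{15}+1 .
\]
\end{theorem}

The next two subsections prove the lower bound, and the two after them construct the examples.

\subsection{Deforming the base}

\begin{proposition}\label{prop:deform}
Let $T$ be a smooth irreducible variety, and let $\cB\to T$ be a smooth projective family of genus $g$ curves. Let $\cS\subset\cB$ be a union of $n$ disjoint sections. Suppose that $F:\cB\setminus\cS\to\cM$ is non-constant on every fibre.
\begin{enumerate}
\item[(i)] If $T\to\cM_{g,n}$ is unramified, then $\dim T\le 2g+n+m-3$.
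\item[(ii)] If $T\to\cM_g$ is unramified and $F$ is primitive on every fibre, then $\dim T\le g+n+m-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may replace $T$ by a dense open subset at any point.

{\em Step 1: extending the differential.} Choose a finite surjection $M'\to\oM$ from a proper scheme. Let $\rho:\cB'\to\cB$ be the normalisation of $\cB$ in a dominant component of $(\cB\setminus\cS)\times_{\oM}M'$. The singular locus of $\cB'$ and the indeterminacy locus of $\cB'\dashrightarrow M'$ have codimension at least two, so neither dominates $T$. After shrinking $T$, we may therefore assume the following.
\begin{itemize}
\item The family $\cB'\to T$ is smooth, and $F\circ\rho$ extends to $F':\cB'\to\oM$.
\item The divisor $\cS'=\rho^{-1}(\cS)_{\rm red}$ is \'etale over $T$. Near each of its points, $\rho$ has the form $(w,t)\mapsto(w^k,t)$.
\end{itemize}
The preimage of $\Delta$ is contained in $\cS'$, so logarithmic forms on $\oM$ pull back to sections of $\Omega^1_{\cB'}(\log\cS')$. Near $\cS'$, this sheaf equals $\rho^*\Omega^1_{\cB}(\log\cS)$. Hence the pullback under $\rho$ of the codifferential of $F$ extends to a map
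\begin{equation}\label{eq:codiff}
F'^*\Omega^1_{\oM}(\log\Delta)\longrightarrow\rho^*\Omega^1_{\cB}(\log\cS).
\end{equation}

{\em Step 2: the normal sheaf.} Let $(B,S)$ be the fibre over a general $t\in T$. Put $V=T_tT$ and $E=\Omega^1_{\cB}(\log\cS)|_B$. There is an exact sequence
\begin{equation}\label{eq:KS}
0\longrightarrow T_B(-S)\longrightarrow E^\vee\longrightarrow V\otimes\cO_B\longrightarrow0,
\end{equation}
whose connecting homomorphism is the Kodaira--Spencer map of the pointed family.

Let $Q\subset E$ be the saturated subsheaf that agrees generically with the image of $F^*\Omega^1_{\cM}|_{B\setminus S}$. Its rank is at most $m$. Restrict \eqref{eq:codiff} to a component of $\rho^{-1}(B)$. The image is a subsheaf of $\rho^*Q$ of full rank, and by (H2) it is a quotient of a nef bundle. Thus $\deg Q\ge0$.

The map $E^\vee\to Q^\vee$ is surjective. Its restriction to $T_B(-S)$ is injective, because $F$ is non-constant on $B\setminus S$. Define $\cN$ by
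\begin{equation}\label{eq:normal}
0\longrightarrow T_B(-S)\longrightarrow Q^\vee\longrightarrow\cN\longrightarrow0 .
\end{equation}
Then $\cN$ is a quotient of $V\otimes\cO_B$. Its rank is at most $m-1$, and its degree is
\[
2g-2+n-\deg Q\le2g-2+n .
\]

{\em Step 3: proof of (i).} The sequence \eqref{eq:KS} maps to \eqref{eq:normal}, by the identity on $T_B(-S)$. So the Kodaira--Spencer map factors as
\[
V\longrightarrow H^0(\cN)\longrightarrow H^1(T_B(-S)).
\]
The composition is injective by hypothesis. Lemma~\ref{lem:sections}(i) now gives $\dim V\le 2g-2+n+(m-1)$.

{\em Step 4: proof of (ii).} Let $\cN'$ be $\cN$ modulo torsion. We claim that $V\to H^0(\cN')$ is injective. This is the lemma of Arbarello and Cornalba~\cite{AC}, and we give the argument in our setting.

A vector $v$ lies in the kernel exactly when $dF(\tilde v)\in dF(T_xB)$ for general $x\in B$ and any lift $\tilde v\in T_x\cB$ of $v$. After shrinking $T$, these kernels form a subbundle of its tangent bundle. Suppose that this subbundle is non-zero, and choose a small embedded disc $U\subset T$ that is everywhere tangent to it. On the surface $(\cB\setminus\cS)|_U$, the map $F$ has rank at most one.

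Apply the constant rank theorem near a point at which $F$ is an immersion along the fibre. It shows that the images in $M$ of any two nearby fibres have infinitely many points in common. These images are irreducible algebraic curves, so their closures agree. Since $F$ is primitive on each fibre, the nearby fibres are all isomorphic. This contradicts the assumption that $T\to\cM_g$ is unramified, and proves the claim.

If $\cN'=0$, then $V=0$. Otherwise, Lemma~\ref{lem:sections}(ii) gives $\dim V\le g+n+(m-1)-1$.
\end{proof}

\begin{corollary}\label{cor:trdeg}
Let $F:B\setminus S\to\cM$ be non-constant, with $|S|=n$. Then $(B,S)$ has transcendence degree at most $2g+n+m-3$. If $F$ is primitive, then $B$ has transcendence degree at most $g+n+m-2$.
\end{corollary}

\begin{proof}
The data are defined over a finitely generated $\Qbar$-subalgebra of $\C$. They spread out to a family over its spectrum $T_0$. The transcendence degree in question is the dimension of the image of $T_0$ in $\cM_{g,n}$ or $\cM_g$. Being non-constant, or primitive, passes from the geometric generic fibre to all fibres over a dense open subset of $T_0$. In this subset, choose an irreducible subvariety that is dominant and generically finite over the image. Shrink it until it is smooth and unramified over the moduli stack, and apply Proposition~\ref{prop:deform}.
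\end{proof}

\subsection{Maps that factor through an orbifold}

\begin{proposition}\label{prop:orbifold}
Let $B$ be very general of genus $g\ge4$. If $F:B\setminus S\to\cM$ is non-constant and not primitive, then $5|S|\ge6g-5$.
\end{proposition}

\begin{proof}
Let $Z^\circ$ be the normalisation of the closure in $M$ of the image of $F$, and let $Z$ be its smooth completion. The induced map $\varphi:B\to Z$ has degree $e\ge2$. By Lemma~\ref{lem:general}, we have $Z\cong\PP^1$, and $\varphi$ has at least $3g$ branch points.

{\em Step 1: the orbifold structure.} Take the preimage in $\X$ of the closed image curve, and let $Y$ be its normalisation. This is a possibly disconnected Riemann surface. The group $\Gamma$ acts on it properly discontinuously, with quotient $Z^\circ$. For $z\in Z^\circ$, let $\nu_z$ be the local degree of $Y\to Z^\circ$ at any point over $z$. For $z\in Z\setminus Z^\circ$, put $\nu_z=\infty$.

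Near any $x\in B\setminus S$, the map $F$ lifts to $\X$ and hence to $Y$. It follows that
\begin{equation}\label{eq:divides}
\nu_{\varphi(x)}\text{ is finite and divides the ramification index of }\varphi\text{ at }x
\qquad\text{for all }x\notin S .
\end{equation}
In particular, only finitely many points $z_1,\dots,z_k$ have $\nu_z>1$. Write their orders as $\nu_1\le\dots\le\nu_k$, and put $w_i=1-1/\nu_i$. We have
\begin{equation}\label{eq:hyperbolic}
w_1+\dots+w_k>2 .
\end{equation}
Indeed, each component of $Y$ is an orbifold cover of $(Z^\circ,\nu)$. If \eqref{eq:hyperbolic} failed, its universal cover would be $\C$ or $\PP^1$. This would give a non-constant holomorphic map from $\C$ to the bounded domain $\X$.

{\em Step 2: counting ramification.} Let $s_i$ be the number of points of $S$ over $z_i$, and let $u_i=e-|\varphi^{-1}(z_i)|$. By \eqref{eq:divides}, at most $(e-s_i)/\nu_i$ points over $z_i$ lie outside $S$. Hence
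\begin{equation}\label{eq:u}
u_i\ge w_i(e-s_i).
\end{equation}
For any $I\subseteq\{1,\dots,k\}$, at least $3g-|I|$ branch points lie outside $\{z_i:i\in I\}$. The Riemann--Hurwitz formula gives $\sum_{i\in I}u_i+3g-|I|\le2g-2+2e$. Taking convex combinations over the subsets $I$, we obtain
\begin{equation}\label{eq:cube}
\sum_{i=1}^k t_i(u_i-1)\le 2e-g-2\qquad\text{for all }(t_1,\dots,t_k)\in[0,1]^k .
\end{equation}
Suppose that $0\le c_i\le w_i$ and $\sum c_i=2$. Put $t_i=c_i/w_i$ in \eqref{eq:cube} and use \eqref{eq:u}. The degree $e$ cancels, leaving
\begin{equation}\label{eq:key}
|S|\cdot\max_i c_i\ \ge\ \sum_i c_is_i\ \ge\ g+2-\sum_i\frac{c_i}{w_i}.
\end{equation}

{\em Step 3: choosing the weights.} By \eqref{eq:hyperbolic}, we have $k\ge3$. If $k\ge4$, take four of the $c_i$ equal to $\frac12$ and the rest zero. Then $|S|\ge2g-4$, which is at least $\frac{6g}{5}-1$ for $g\ge4$.

If $k=3$, then \eqref{eq:hyperbolic} leaves the following cases. In each, we take the weights of a Euclidean triangle orbifold.
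\[
\begin{array}{c|c|c}
\text{case}&\text{Euclidean signature}&(c_1,c_2,c_3)\\ \hline
\nu_1\ge3&(3,3,3)&(2/3,\ 2/3,\ 2/3)\\
\nu_1=2,\ \nu_2\ge4&(2,4,4)&(1/2,\ 3/4,\ 3/4)\\
\nu_1=2,\ \nu_2=3,\ \nu_3\ge7&(2,3,6)&(1/2,\ 2/3,\ 5/6)
\end{array}
\]
Since $\sum w_i>\sum c_i$, we have $\sum c_i/w_i<3$. So \eqref{eq:key} gives $|S|\max c_i>g-1$. In all three cases, $5|S|>6g-6$, as required.
\end{proof}

\subsection{Functions with triple zeros and double poles}

To attain the bound, we need a double Hurwitz space that dominates $\cM_g$. The infinitesimal argument below is modelled on the treatment of pencils in~\cite{AC}.

\begin{proposition}\label{prop:dominant}
Let $\alpha$ and $\beta$ be partitions of $e$ with $\ell(\alpha)+\ell(\beta)=g$. Suppose that $\alpha$ has a part equal to $3$ and $\beta$ has a part equal to $2$. Then $H_g(\alpha,\beta)\to\cM_g$ is dominant, and its image contains every very general curve.
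\end{proposition}

\begin{proof}
The space $H_g(\alpha,\beta)$ is non-empty of dimension $3g-2$. Choose a small chart $U$ on which the map to Teichm\"uller space has constant rank, with image a submanifold and with connected fibres. Suppose that the rank is less than $3g-3$.

Fix $\varphi:B\to\PP^1$ in $U$, and let $P$ be the reduced divisor $\varphi^{-1}\{0,\infty\}$. The form $d\varphi/\varphi$ has divisor $R-P$, so $T_B(R)\cong\cO_B(P)$. Put $W=H^0(\cO_B(P))$. By \eqref{eq:schiffer}, the fibre of $U$ through $\varphi$ has dimension $\dim W$. Our assumption on the rank gives $\dim W\ge2$.

This fibre is a holomorphic family of functions $\varphi_\tau$ on the fixed curve $B$. Their zeros and poles have constant multiplicities, so a tangent vector to the fibre determines an element $u=\dot\varphi/\varphi$ of $W$. The values of $u$ on $R$ are the logarithmic derivatives of the branch points, which are coordinates on $U$. The assignment is therefore injective. By comparing dimensions, we see that every $u\in W$ arises in this way.

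Let $\eta\ne0$ be a quadratic differential on $B$ that is conormal to the image of $U$. It annihilates the Kodaira--Spencer image at every point of the fibre. So it vanishes on the ramification divisor $R_\tau$ for every $\tau$. As $\eta$ has finitely many zeros, $R_\tau=R$ is constant. Differentiating $d\varphi_\tau/\varphi_\tau$ with respect to $\tau$, we find that $du$ vanishes on $R$ for all $u\in W$. Since $du$ has at most double poles along $P$, the formula
\[
Du=\frac{du}{d\varphi/\varphi}
\]
defines an endomorphism of $W$.

Suppose that $Du=\lambda u$ with $u\ne0$. Taking residues of $du/u$ gives $\ord_xu=\lambda\ord_x\varphi$ for all $x$. At a triple zero and a double pole of $\varphi$, we find that $3\lambda$ and $-2\lambda$ are integers, each at least $-1$. This forces $\lambda=0$. So $D$ is nilpotent, and its kernel consists of the constants. Since $\dim W\ge2$, some $u\in W$ satisfies $Du=1$. But then $du=d\varphi/\varphi$ has non-zero residues, which is impossible.

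The map is therefore dominant. Its image is constructible and defined over $\Qbar$, so it contains every very general curve.
\end{proof}

\begin{proposition}\label{prop:elliptic}
Let $B$ be very general of genus $g\ge4$. There is a set $S\subset B$ of $\lceil6g/5\rceil-1$ points and a smooth family of elliptic curves over $B\setminus S$ with non-constant $j$-invariant.
\end{proposition}

\begin{proof}
Choose $\alpha$ and $\beta$ from the following table, in which exponents denote repeated parts.
\[
\begin{array}{c|c|c|c|c}
g&e&\alpha&\beta&|S|\\ \hline
5k&6k&(3^{2k})&(2^{3k})&6k-1\\
5k+1&6k&(3^{2k})&(2^{3k-1},1,1)&6k+1\\
5k+2&6k+1&(3^{2k},1)&(2^{3k},1)&6k+2\\
5k+3&6k+3&(3^{2k+1})&(2^{3k+1},1)&6k+3\\
5k+4&6k+4&(3^{2k+1},1)&(2^{3k+2})&6k+4
\end{array}
\]
Proposition~\ref{prop:dominant} provides a function $\varphi$ on $B$ with these profiles. Rescale it so that $1$ is one of its simple branch points. Let $S$ consist of the $e-1$ points over $1$, together with the simple zeros and simple poles. The size of $S$ is shown in the last column, and equals $\lceil6g/5\rceil-1$ in each row.

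On $B^\circ=B\setminus S$, the divisor of $\varphi$ is $3D_1-2D_2$, with $D_1$ and $D_2$ effective and disjoint. The divisor of $\varphi-1$ is $-2D_2$. As $S$ is non-empty, $\Pic(B^\circ)$ is a quotient of the Jacobian of $B$ and is therefore divisible. Choose a line bundle $L$ on $B^\circ$ and a rational section $v$ of $L^{2}$ with divisor $D_2-D_1$. Then $A=\varphi v^2$ and $C=\varphi v^3$ are regular sections of $L^4$ and $L^6$, with divisors $D_1$ and $D_2$. The Weierstrass equation
\[
y^2=x^3-3Ax+2C
\]
has discriminant $1728(A^3-C^2)=1728(\varphi-1)C^2$, which vanishes nowhere on $B^\circ$. Its $j$-invariant is $1728\,\varphi/(\varphi-1)$.
\end{proof}

\subsection{From elliptic curves to curves of higher genus}

We now take double covers of $\PP^1$ branched over the $x$-coordinates of torsion points. These configurations were used by Huxford and Schillewaert to construct holomorphic maps between configuration spaces~\cite{HS}.

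Let $c(N)$ be the number of points of exact order $N$ on an elliptic curve, counted up to sign. Thus $c(1)=1$ and $c(2)=3$, while
\[
c(N)=\frac{N^2}{2}\prod_{p\mid N}\Big(1-\frac1{p^2}\Big)\qquad\text{for }N\ge3 .
\]

\begin{lemma}\label{lem:sum}
For every $h\ge3$, there is a finite set $\Sigma$ of positive integers with $\sum_{N\in\Sigma}c(N)=2h+2$. It can be chosen so that either $|\Sigma|\ge2$, or $\Sigma=\{N\}$ with $N\ge5$ and $N\ne6$.
\end{lemma}

\begin{proof}
For $N\ge5$, the number $a_N=c(N)/12$ is an integer. This follows from $24\mid p^2-1$ if $N$ has a prime factor $p\ge5$. Otherwise, $N$ is a multiple of $6$, $8$ or $9$, and it follows directly from the formula.

We have $(a_5,a_6,a_7)=(1,1,2)$. Since $\prod_p(1-p^{-2})>\frac35$, we also have $N^2/40\le a_N\le N^2/24$. For $N\ge7$, it follows that
\[
a_{N+1}\le\frac{(N+1)^2}{24}\le\frac{3(N-1)^2}{40}\le a_N+a_{N-1}+a_{N-2}.
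\]
So every term is at most one more than the sum of its predecessors. By induction, every non-negative integer is a sum of terms $a_N$ with distinct indices $N\ge5$.

The sets $\emptyset$, $\{1,2\}$, $\{4\}$, $\{1,2,3\}$, $\{3,4\}$ and $\{1,2,3,4\}$ have $c$-sums $0,4,6,8,10$ and $14$. Every even integer at least $8$ is one of these plus a non-negative multiple of $12$. This gives $\Sigma$. It cannot be $\{4\}$, since $2h+2\ge8$. If it is $\{6\}$, replace it by $\{5\}$.
\end{proof}

\begin{proposition}\label{prop:hyperelliptic}
Suppose that a smooth affine curve $B^\circ$ carries a smooth family $\mathcal E$ of elliptic curves with non-constant $j$-invariant. Then it carries a non-isotrivial smooth proper family of curves of every genus $h\ge3$.
\end{proposition}

\begin{proof}
Take $\Sigma$ from Lemma~\ref{lem:sum}. The points of $\mathcal E$ whose exact order lies in $\Sigma$ map onto a reduced divisor in the $\PP^1$-bundle $\mathcal E/\{\pm1\}$. This divisor is \'etale over $B^\circ$ of degree $2h+2$. The degree is even and $\Pic(B^\circ)$ is divisible, so the divisor class has a square root. The corresponding double cover is a smooth family of hyperelliptic curves of genus $h$.

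If the family were isotrivial, all cross-ratios of its branch points would be locally constant. To rule this out, approach a pole of $j$ along a path, and write the elliptic fibres as $\C^*/q^{\mathbb Z}$ with $q\to0$. The function
\[
x(w)=\sum_{k\in\mathbb Z}\frac{q^kw}{(1-q^kw)^2}
\]
is a coordinate on the quotient by $\pm1$.

For a root of unity $\zeta$, the value $x(\zeta)$ tends to $(\zeta+\zeta^{-1}-2)^{-1}\in\PP^1\setminus\{0\}$. This limit determines $\zeta$ up to inversion. By the last condition in Lemma~\ref{lem:sum}, at least two branch points have distinct non-zero limits.

The set $\Sigma$ also contains some $N\ge2$. The points $\zeta q^{1/N}$ with $\zeta^N=1$ give $N$ distinct branch points, all of which tend to $0$. Hence some cross-ratio of four distinct branch points tends to $0$, $1$ or $\infty$. It never takes these values, so it is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
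Consider a non-isotrivial fibration over a very general curve $B$, with singular fibres over $S$. Let $F:B\setminus S\to\cM$ be its moduli map. If $F$ is primitive, Corollary~\ref{cor:trdeg} gives $3g-3\le g+|S|+m-2$, so that
\begin{equation}\label{eq:primitive}
|S|\ge2g-m-1 .
\end{equation}
The right side is $2g-3h+2$. If $F$ is not primitive, Proposition~\ref{prop:orbifold} gives $|S|\ge\lceil6g/5\rceil-1$. This proves \eqref{eq:lower}.

The upper bound follows from Propositions~\ref{prop:elliptic} and~\ref{prop:hyperelliptic}, on taking the relatively minimal model over $B$.

Finally, suppose that $3\le h\le\frac{4g}{15}+1$. Then $g\ge8$, and the integer $2g-3h+2$ is at least $\frac{6g}{5}-1$. So the two bounds agree.
\end{proof}

\section{Consequences of the proof}\label{sec:consequences}

\subsection{Special base curves}

Corollary~\ref{cor:trdeg} does not assume that the base is general. It therefore bounds the size of the exceptional locus in Theorem~\ref{thm:LL}.

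\begin{theorem}\label{thm:codim}
Let $g,h\ge2$ and $n\ge0$. Consider the pointed curves $(B;p_1,\dots,p_n)$ for which $B\setminus\{p_1,\dots,p_n\}$ carries a non-isotrivial smooth proper family of curves of genus $h$. They lie in a countable union of subvarieties of $\cM_{g,n}$ of codimension at least $g-3h+3$. In particular, a very general pointed curve carries such a family only if $h\ge\frac g3+1$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:trdeg}, each such pointed curve lies in a $\Qbar$-subvariety of dimension at most $2g+n+3h-6$. There are only countably many of these.
\end{proof}

For fixed $h\ge3$, this codimension is optimal up to an additive constant. Since $\cM_h$ contains complete curves, there is a non-isotrivial smooth fibration of genus $h$ over some curve of genus $q\ge2$. For large $g$, pull it back to the double covers of genus $g$, which have $2g-4q+2$ branch points. By the theorem of de Franchis, these covers have $2g-4q+2$ moduli as abstract curves. Adding arbitrary marked points gives a locus of codimension $g+4q-5$.

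\subsection{Fibrations with few singular fibres}

Our examples are built from the modular orbifold, which has signature $(2,3,\infty)$. Every fibration close to the minimum has a similar origin.

\begin{corollary}
Consider a non-isotrivial fibration of genus $h$ with $s$ singular fibres over a very general curve of genus $g\ge5$. Suppose that $s<\frac43(g-1)$ and $s<2g-3h+2$. Then its moduli map factors through an orbifold $\PP^1$ of signature $(2,3,\nu)$ with $7\le\nu\le\infty$, in the sense of \eqref{eq:divides}.
\end{corollary}

\begin{proof}
By \eqref{eq:primitive}, the moduli map is not primitive. In Step 3 of the proof of Proposition~\ref{prop:orbifold}, the case $k\ge4$ gives $s\ge2g-4\ge\frac43(g-1)$. The first two rows of the table give $s>\frac43(g-1)$. Only the last row remains.
\end{proof}

\section{Generalisation to abelian varieties}\label{sec:abelian}

The same minimum governs the bad reduction of abelian varieties over the function field of a very general curve. Elliptic curves are the case $h=1$.

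\begin{theorem}
Let $B$ be very general of genus $g\ge4$, and let $h\ge1$ satisfy $h(h+1)\le\frac{8g}{5}$. The least number of places of bad reduction of a non-isotrivial principally polarised abelian variety of dimension $h$ over $\C(B)$ is $\lceil6g/5\rceil-1$.
\end{theorem}

\begin{proof}
Take $\cM=\mathcal A_h$, which has dimension $m=h(h+1)/2$. Property (H1) holds because Siegel space is biholomorphic to a bounded domain. For (H2), take a smooth toroidal compactification. Its logarithmic cotangent bundle is the symmetric square of the Hodge bundle~\cite[Chapter~IV]{FC}. The Hodge bundle is nef on curves that meet the interior, by the semipositivity theorem for canonical extensions~\cite{fujita,zucker}.

Corollary~\ref{cor:trdeg} and Proposition~\ref{prop:orbifold} therefore apply. Since $m\le\frac{4g}{5}$, the bound \eqref{eq:primitive} is at least $\frac{6g}{5}-1$. So there are at least $\lceil6g/5\rceil-1$ places of bad reduction, whether or not the moduli map is primitive. Equality is attained by the product of the family in Proposition~\ref{prop:elliptic} with a constant principally polarised abelian variety of dimension $h-1$.
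\end{proof}

\appendix

\section{Data}

The first table lists some values given by Theorem~\ref{thm:main}.
\[
\begin{array}{c|cccccc}
g&8&12&15&19&30&100\\ \hline
\text{range of }h&3&3\text{--}4&3\text{--}5&3\text{--}6&3\text{--}9&3\text{--}27\\
\sigma(g,h)&9&14&17&22&35&119
\end{array}
\]
The second lists sets of torsion orders that produce extremal fibrations of small fibre genus.
\[
\begin{array}{c|ccccccc}
h&3&4&5&6&7&8&9\\ \hline
\Sigma&\{1,2,3\}&\{3,4\}&\{5\}&\{1,2,3,4\}&\{1,2,5\}&\{4,5\}&\{1,2,3,5\}
\end{array}
\]

\end{document}
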